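\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumitem,lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\Prob}{\mathscr{P}}
\newcommand{\leb}{\mathscr{L}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\wBE}{\mathsf{BE}_w}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
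\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Singular sub-Riemannian Wasserstein geodesics]{Singular Wasserstein geodesics and the independence of Lagrangian and Eulerian curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Wasserstein geodesic, absolute continuity, sub-Riemannian manifold, Bakry--\'Emery curvature condition, entropy, measure contraction property}

\subjclass[2020]{Primary 53C17, 49Q22. Secondary 53C23, 47D07}

\begin{abstract}
We solve in the negative the singularity problem for sub-Riemannian Wasserstein geodesics. On a smooth, compact and equiregular manifold of step $3$, all of whose minimizers are normal, a geodesic issuing from an absolutely continuous measure collapses onto a hypersurface at interior times. The manifold satisfies the weak Bakry--\'Emery condition, but no distorted convexity inequality for the entropy. Conversely, we show that the interpolation inequality of the Heisenberg group does not imply the weak Bakry--\'Emery condition, even when the heat flow is linear.
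\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Riemannian and the \texorpdfstring{$\RCD$}{RCD} frameworks}

A lower bound $K$ on the Ricci curvature of a Riemannian manifold can be expressed in two ways. The \emph{Eulerian} one is the estimate
\[
\Gamma(\PP_tf)\le e^{-2Kt}\,\PP_t\Gamma(f)
\]
for the heat semigroup, where $\Gamma(f)=|\nabla f|^2$. The \emph{Lagrangian} one is the $K$-convexity of the entropy along geodesics of the Wasserstein distance $W_2$. The two are equivalent~\cite{CMS01,vRS05}, and they remain so in $\RCD$ spaces~\cite{AGS15}.

The Lagrangian description has a qualitative core: optimal transport does not compress positive volume into zero volume before the final time. On every complete Riemannian manifold, with or without curvature bounds, each $W_2$-geodesic $(\mu_s)_{s\in[0,1]}$ satisfies
\begin{equation}\label{eq:ac}
\mu_0\ll\m\quad\implies\quad\mu_s\ll\m\quad\text{for all }s\in[0,1),
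\end{equation}
where $\m$ is the volume measure, see~\cite[Theorem~8.7]{V09}.

\subsection{The sub-Riemannian framework}

Both descriptions fail on sub-Riemannian manifolds that are not Riemannian~\cite{DM05,J09,RS23}, and each has a substitute.

The Eulerian substitute is the \emph{weak Bakry--\'Emery condition} $\wBE(\cc,\infty)$ of Stefani~\cite{S22},
\begin{equation}\label{eq:wBE}
\Gamma(\PP_tf)\le\cc^2(t)\,\PP_t\Gamma(f),
\end{equation}
in which $\cc(t)$ need not tend to $1$ as $t\to0^+$. It was proved on Carnot groups by Driver--Melcher~\cite{DM05} and Melcher~\cite{M08}. Baudoin--Yang~\cite{BY26} have recently obtained it on all compact sub-Riemannian manifolds.

The Lagrangian substitutes are the measure contraction property $\MCP$ and the interpolation inequalities of Balogh--Krist\'aly--Sipos~\cite{BKS18} and Barilari--Rizzi~\cite{BR19}. In the Heisenberg group $\mathbb H^1$, if $\mu_s=\varrho_s\m=(T_s)_\sharp\mu_0$ is the geodesic between two compactly supported absolutely continuous measures, then
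\begin{equation}\label{eq:interp}
\varrho_s(T_s)^{-1/3}\ge(1-s)^{5/3}\varrho_0^{-1/3}+s^{5/3}\varrho_1(T_1)^{-1/3}\qquad\mu_0\text{-a.e.}
\end{equation}
This gives the \emph{distorted convexity} of the entropy,
\begin{equation}\label{eq:distorted}
\Ent_\m(\mu_s)\le(1-s)\,\Ent_\m(\mu_0)+s\,\Ent_\m(\mu_1)+w(s),
\end{equation}
with
\begin{equation}\label{eq:w}
w(s)=-2\log\big((1-s)^{1-s}s^s\big).
\end{equation}

For metric-measure groups, Stefani~\cite{S22} showed that~\eqref{eq:wBE} is equivalent to a convexity inequality in which $\mu_s$ is first smoothed by the heat flow. He presented this as a partial step towards a link between~\eqref{eq:wBE} and~\eqref{eq:distorted}, and asked whether his condition implies some weak form of $\MCP$. The smoothing is there to get round a basic open question.

\medskip
\noindent\textbf{The singularity problem.} \emph{Does~\eqref{eq:ac} hold on every complete sub-Riemannian manifold?}
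\medskip

Ambrosio--Rigot~\cite[Section~7]{AR04} raised the question in the Heisenberg group, where Figalli--Juillet~\cite{FJ08} answered it positively. Figalli--Rifford~\cite[Theorem~3.5]{FR10} proved~\eqref{eq:ac} when the squared distance is locally semiconcave off the diagonal, in particular in the absence of abnormal minimizers. Cavalletti--Mondino~\cite{CM17} proved it in essentially non-branching $\MCP$ spaces.

Recent counterexamples concern different properties. The $\MCP$ condition holds on compact analytic structures of step $2$~\cite{BaR20}, but fails for the Martinet and Engel structures~\cite{BoR25} and for a smooth structure of step $2$ without abnormal minimizers~\cite{RZ26}. These are failures of a uniform \emph{rate} of contraction, and in the last example~\eqref{eq:ac} holds by~\cite{FR10}. The Sard conjecture has been disproved for smooth distributions~\cite{LRT26,WZ26}, but this is a statement on abnormal curves and not on optimal transport.

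\subsection{Singular Wasserstein geodesics}

Our main result is that the singularity problem has a negative answer. Below, a \emph{smooth measure} is a measure with smooth positive density in charts, such as the Popp measure.

\begin{theorem}[Singular Wasserstein geodesics]\label{thm:main}
There exist a smooth, compact, connected and equiregular sub-Riemannian manifold $\M$ of dimension $7$, rank $4$ and step $3$, and a compact subset $\Sigma$ of a Lipschitz hypersurface of $\M$, such that the following hold for every smooth measure $\m$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:collapse}
There are a Borel set $A$ with $\m(A)>0$ and $\mu_1\in\Prob(\M)$ such that $\mu_0=\m(A)^{-1}\m|_A$ and $\mu_1$ are joined by exactly one $W_2$-geodesic, and
\[
\mu_s(\Sigma)=1\qquad\text{for all }s\in[\tfrac12,1].
\]
The optimal plan is unique and is induced by a map.
\item\label{it:smooth}
For every $\mu_0\in\Prob(\M)$ with positive density there is $\mu_1\in\Prob(\M)$ such that every $W_2$-geodesic from $\mu_0$ to $\mu_1$ satisfies
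\[
\mu_s(\Sigma)>0\qquad\text{for all }s\in(0,1].
\]
\item\label{it:entropy}
For every $s\in(0,1)$ and $w\in\R$ there are $\mu_0,\mu_1\in\Prob(\M)$ with bounded densities, joined by exactly one $W_2$-geodesic, such that
\[
\Ent_\m(\mu_s)>(1-s)\,\Ent_\m(\mu_0)+s\,\Ent_\m(\mu_1)+w.
\]
\item\label{it:tame}
Every length minimizer of $\M$ is normal, and hence smooth. The endpoints of the abnormal curves issuing from any given point form a negligible set.
\end{enumerate}
\end{theorem}

By~\ref{it:smooth}, the singularity does not come from a lack of regularity of the initial measure: it appears instantly even when $\mu_0$ is the normalized volume. By~\ref{it:tame}, it comes neither from strictly abnormal minimizers nor from a failure of the Sard property. The structure is explicit, see~\eqref{eq:frame}. It can be taken to be an arbitrarily small $C^\infty$ perturbation of a compact quotient of the Carnot group $\mathbb H^1\times\mathbb E$, where $\mathbb E$ is the Engel group.

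\subsection{Independence of the two approaches}

The manifold $\M$ satisfies~\eqref{eq:wBE} by~\cite{BY26}. Thus the Eulerian condition does not even yield the qualitative property~\eqref{eq:ac}. Our second result excludes the opposite implication. \emph{Admissible} spaces are those of~\cite{S22}; their heat flow is linear, see Section~\ref{subsec:BE}.

\begin{theorem}[Interpolation without gradient bounds]\label{thm:converse}
There is a compact admissible metric-measure space satisfying $\MCP(0,5)$, the inequality~\eqref{eq:interp}, and~\eqref{eq:distorted} with $w$ as in~\eqref{eq:w}, whose Laplacian has a bounded eigenfunction that is not Lipschitz. This space does not satisfy $\wBE(\cc,\infty)$ for any $\cc$.
\end{theorem}

\begin{corollary}[Independence]\label{cor:indep}
Among compact admissible spaces:
\begin{enumerate}[label=(\roman*)]
\item the condition $\wBE(Ce^{-Kt},\infty)$, even with $K>0$, implies neither~\eqref{eq:ac} nor~\eqref{eq:distorted} for any finite function $w$;
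\item the inequalities~\eqref{eq:interp} and~\eqref{eq:distorted} of the Heisenberg group do not imply $\wBE(\cc,\infty)$ for any $\cc$.
\end{enumerate}
\end{corollary}

We stress the limits of Theorem~\ref{thm:main}. In~\ref{it:collapse} and~\ref{it:smooth} the final measure $\mu_1$ is not absolutely continuous, as the singularity problem allows. For two absolutely continuous marginals we prove only~\ref{it:entropy}. Moreover, the construction needs step at least $3$ and a non-analytic coefficient, so it says nothing about step $2$ or about Carnot groups.

\subsection{The idea of the construction}

Our geodesics travel along a coordinate $x_1$. While $x_1<1$, a horizontal control moves a second coordinate $z$ at first order, and geodesics with different momenta $p$ in the direction $z$ are focused onto the same value of $z$. At $x_1=1$ this control stops acting on $z$, and the focused geodesics continue together. This is the time reversal of the branching mechanism of Mietton--Rizzi~\cite{MR20}, which occurs when the corank of a normal geodesic jumps.

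The difficulty is to make this happen, optimally, for a set of initial points of \emph{positive measure}. In the region $x_1>1$, the direction $\de_z$ must still be generated by brackets of some horizontal fields $Y_1,Y_2$. Our geodesics do not move along these fields, so a Kantorovich potential $S$ should satisfy
\begin{equation}\label{eq:frobenius}
Y_1S=Y_2S=0,\qquad\de_zS=p\ne0
\end{equation}
on a set of positive measure. For smooth $S$ this is impossible, since $\de_z$ is a commutator of the $Y_i$'s.

Without smoothness, one can prescribe a non-closed gradient on a Cantor set of positive measure. This idea is due to Alberti~\cite{A91}, and Balogh~\cite{B03} used it to build surfaces with large characteristic sets. A vanishing gradient is not enough for optimality, however. A detour of length $\delta$ along the $Y_i$'s costs only about $\delta^2$, so $S$ must vary by $O(\delta^2)$ along it. When $\de_z$ is a commutator of length three, there is room for this. Proposition~\ref{prop:flat} provides such a function, from which we obtain explicit calibrations.

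\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the notation and the results that we quote. In Section~\ref{sec:manifold} we define $\M$ and prove Theorem~\ref{thm:main}\ref{it:tame}. Section~\ref{sec:calibration} is devoted to the calibrations, and Section~\ref{sec:transport} to the rest of Theorem~\ref{thm:main}. In Section~\ref{sec:converse} we prove Theorem~\ref{thm:converse} and Corollary~\ref{cor:indep}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normal and abnormal curves}

Let $F_1,\dots,F_k$ be smooth, pointwise independent vector fields on a manifold. A curve $\gamma\colon[0,1]\to M$ is \emph{horizontal}, with \emph{control} $u\in L^2([0,1];\R^k)$, if $\dot\gamma=\sum_iu_iF_i(\gamma)$. Its \emph{length} is $\int_0^1|u|$ and its \emph{energy} is $\int_0^1|u|^2$. If the fields are bracket generating, minimizing the length defines the distance $\dd$. Length minimizers with constant speed minimize the energy.

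Let $h_i(\lambda)=\langle\lambda,F_i\rangle$, and let $\lambda$ be a lift of $\gamma$ to the cotangent bundle solving $\dot\lambda=\sum_iu_i\vec h_i(\lambda)$. The curve is \emph{normal} if some such lift satisfies $h_i(\lambda)=u_i$ for all $i$. It is \emph{abnormal} if some nonzero lift satisfies $h_i(\lambda)=0$ for all $i$.

We will use the Lagrange multiplier rule in the following form, which does not need the bracket generating condition, see~\cite[Chapter~8]{ABB20}. If $\gamma$ is neither normal nor abnormal, then the map sending a control to the pair formed by its endpoint and its energy is a submersion at $u$. In particular, energy minimizers are normal or abnormal.

\subsection{Wasserstein geodesics and entropy}

Let $(X,\dd)$ be a compact geodesic space. For $\mu_0,\mu_1\in\Prob(X)$, the number $W_2^2(\mu_0,\mu_1)$ is the minimum of $\int\dd^2\di\pi$ among the couplings $\pi$ of $\mu_0$ and $\mu_1$. A curve $(\mu_s)_{s\in[0,1]}$ is a constant-speed $W_2$-geodesic if and only if
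\begin{equation}\label{eq:lift}
\mu_s=(\mathsf e_s)_\sharp\Pi\qquad\text{for all }s\in[0,1],
\end{equation}
where $\Pi$ is a probability measure on constant-speed minimizing curves, $\mathsf e_s$ is the evaluation at time $s$, and $(\mathsf e_0,\mathsf e_1)_\sharp\Pi$ is an optimal plan, see~\cite[Corollary~7.22]{V09}.

We set $\Ent_\m(\varrho\m)=\int\varrho\log\varrho\di\m$, and $\Ent_\m(\mu)=+\infty$ if $\mu\not\ll\m$. On a compact manifold, the entropies relative to two smooth measures differ by a bounded amount.

\subsection{The weak Bakry--\'Emery condition}\label{subsec:BE}

Let $(X,\dd)$ be compact and let $\m$ be a finite measure with full support. Following~\cite{S22}, the space is \emph{admissible} if its Cheeger energy is quadratic and every Sobolev function with $\Gamma(f)\le L^2$ has an $L$-Lipschitz representative. It satisfies $\wBE(\cc,\infty)$ if~\eqref{eq:wBE} holds a.e.\ for all Sobolev functions $f$ and all $t>0$. Here $\cc$ is bounded above and away from zero on bounded intervals.

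A compact sub-Riemannian manifold with a smooth measure is admissible. Its Cheeger energy is the horizontal Dirichlet energy, see for example~\cite{RS23}. The next two results enter only in Section~\ref{sec:converse}.

\begin{theorem}[{Baudoin--Yang~\cite[Theorem~8.6]{BY26}}]\label{thm:BY}
On a compact connected sub-Riemannian manifold with a smooth measure, there is $C\ge1$ such that
\[
\sqrt{\Gamma(\PP_tf)}\le Ce^{-\lambda_1t}\,\PP_t\sqrt{\Gamma(f)}
\]
for all Sobolev functions $f$ and all $t>0$, where $\lambda_1>0$ is the spectral gap of the sub-Laplacian.
\end{theorem}

\begin{theorem}[{Stefani~\cite[Corollary~3.21]{S22}}]\label{thm:feller}
If an admissible space satisfies $\wBE(\cc,\infty)$, then $\PP_tf$ has a Lipschitz representative for all $f\in L^2\cap L^\infty$ and $t>0$.
\end{theorem}

\section{The manifold}\label{sec:manifold}

\subsection{The frame}

Fix a smooth $5$-periodic function $\beta\colon\R\to[0,1]$ such that
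\begin{equation}\label{eq:beta}
\beta>0\ \text{ on }(0,1),\qquad\beta=0\ \text{ on }[1,4].
\end{equation}
On $\R^7$, with coordinates $(x,y,z)\in\R^3\times\R^3\times\R$, we declare orthonormal the fields
\begin{equation}\label{eq:frame}
\begin{aligned}
X_1&=\de_{x_1},&X_2&=\de_{x_2}+x_1\de_{x_3}+\beta(x_1)\,\de_z,\\
Y_1&=\de_{y_1},&Y_2&=\de_{y_2}+y_1\de_{y_3}+y_1^2\,\de_z.
\end{aligned}
\end{equation}
We write $u=(u_1,u_2)$ for the controls of $X_1,X_2$, and $v=(v_1,v_2)$ for those of $Y_1,Y_2$. A horizontal curve thus solves
\begin{equation}\label{eq:ode}
\dot x=(u_1,u_2,x_1u_2),\qquad
\dot y=(v_1,v_2,y_1v_2),\qquad
\dot z=\beta(x_1)u_2+y_1^2v_2.
\end{equation}
Each $X_i$ commutes with each $Y_j$, and
\[
[X_1,X_2]=\de_{x_3}+\beta'(x_1)\de_z,\qquad
[Y_1,Y_2]=\de_{y_3}+2y_1\de_z,\qquad
[Y_1,[Y_1,Y_2]]=2\de_z.
\]
Hence the growth vector is $(4,6,7)$ at every point. The fields $Y_1,Y_2$ generate the Engel group in the variables $(y,z)$. Replacing $\beta$ by $0$ would give the Carnot group $\mathbb H^1\times\mathbb E$, and~\eqref{eq:beta} allows $\beta$ to be arbitrarily small in $C^\infty$.

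\subsection{The compact quotient}

Let $\Lambda$ be the group of the maps
\begin{multline*}
(x,y,z)\mapsto\big(x_1+a_1,\ x_2+a_2,\ x_3+a_3+a_1x_1',\\
y_1+b_1,\ y_2+b_2,\ y_3+b_3+b_1y_2,\ z+c+2b_1y_3+b_1^2y_2\big),\qquad x_1':=x_2,
\end{multline*}
with $a_i,b_i,c\in500\Z$. By~\eqref{eq:ode} and the periodicity of $\beta$, these maps preserve the frame. They also preserve the Lebesgue measure. They form a lattice of left translations of $\mathbb H^1\times\mathbb E$, so that $\Lambda$ acts freely, properly and cocompactly. We let
\[
\M=\Lambda\backslash\R^7
\]
with the induced frame.

\begin{lemma}[Lifting short curves]\label{lem:lift}
The cube $\mathcal Q=[-4,4]^7$ embeds in $\M$. Every horizontal curve in $\M$ of length at most $3$ between two points of $\mathcal Q$ lifts to a curve in $\R^7$ between the same two points.
\end{lemma}

\begin{proof}
By~\eqref{eq:ode}, a curve of length at most $3$ starting in $\mathcal Q$ stays in $[-200,200]^7$. A nontrivial element of $\Lambda$ either shifts one of $x_1,x_2,y_1,y_2$ by at least $500$, or is a translation by a nonzero vector of $500\Z^7$. In both cases it moves $[-200,200]^7$ off itself.
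\end{proof}

From now on we regard $\mathcal Q$ as a subset of $\M$.

\subsection{Minimizers and abnormal curves}

Along a lift $\lambda$ of a horizontal curve, the components of $\lambda$ dual to $x_2,x_3,y_2,y_3,z$ are constant. Call them $\xi_2,\xi_3,\eta_2,\eta_3,\zeta$, and set
\[
P(x_1)=\xi_2+\xi_3x_1+\zeta\beta(x_1),\qquad
Q(y_1)=\eta_2+\eta_3y_1+\zeta y_1^2.
\]
The curve is normal if and only if, for some choice of these five constants,
\begin{gather}
u_2=P(x_1),\qquad\dot u_1=-P'(x_1)\,u_2,\label{eq:normal_x}\\
v_2=Q(y_1),\qquad\dot v_1=-Q'(y_1)\,v_2.\label{eq:normal_y}
\end{gather}
If it is abnormal, then $P(x_1)=Q(y_1)=0$ along the curve for some choice of the constants, not all zero. The same description, with the obvious omissions, applies to the systems obtained by discarding $u$ or $v$.

\begin{proposition}[Sard property and normality]\label{prop:tame}
On every abnormal curve of~\eqref{eq:frame}, either $x_1$ or $y_1$ is constant. Every length minimizer is normal.
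\end{proposition}

\begin{proof}
Consider an abnormal curve. If $Q$ is not the zero polynomial, then $y_1$ takes finitely many values and is constant. Otherwise $\zeta=0$, so that $P$ is a nonzero affine function and $x_1$ is constant.

Now let $\gamma$ be a minimizer with constant speed. We can assume that $\gamma$ is abnormal, and we distinguish two cases.

\smallskip
\textit{Case 1: $y_1$ is not constant}. Then $x_1$ is equal to a constant $\bar x_1$, so $u_1=0$. The endpoint depends on $u_2$ only through $\int u_2$, so minimality forces $u_2$ to be a constant $k$. The control $v$ minimizes the energy in the Engel group. It is not abnormal there, since $y_1$ is not constant. Thus~\eqref{eq:normal_y} holds for some $\eta_2,\eta_3,\zeta$. We choose $\xi_2,\xi_3$ so that $P(\bar x_1)=k$ and $P'(\bar x_1)=0$, and~\eqref{eq:normal_x} follows.

\smallskip
\textit{Case 2: $y_1$ is equal to a constant $\bar y_1$}. As before, $v_1=0$ and $v_2$ is a constant $k$. It suffices to solve~\eqref{eq:normal_x}, since~\eqref{eq:normal_y} then holds with $Q(y_1)=k+\zeta(y_1-\bar y_1)^2$.

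Assume that~\eqref{eq:normal_x} has no solution $P$, and let $I$ be the range of $x_1$. Then $I$ is a nondegenerate interval, for otherwise $u_2$ would be constant and a constant $P$ would do. The control $u$ minimizes the energy for the system $X_1,X_2$ in the variables $(x,z)$, so it is abnormal for this system. Hence $P=0$ on $I$ for some $(\xi_2,\xi_3,\zeta)\ne0$. Necessarily $\zeta\ne0$, so $\beta$ agrees on $I$ with an affine function $\ell$. Since $\beta$ is smooth,
\begin{equation}\label{eq:affine}
|\beta-\ell|\le C\dist(\cdot,I)^4\qquad\text{near }I.
\end{equation}

For the Heisenberg system in the variable $x$ alone, $u$ is not normal, by our assumption. It is not abnormal either, because a nonzero affine function cannot vanish on $I$. Therefore, for small $\theta>0$, there is a control at $L^2$-distance $O(\theta)$ from $u$ which has the same endpoint in $x$ and whose energy is smaller by $\theta$. We keep $v$ unchanged. The new curve is shorter than $\gamma$ by at least $c\theta$, for some $c>0$.

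The integral $\int\ell(x_1)u_2$ is determined by the endpoint in $x$. So, by~\eqref{eq:affine}, the new endpoint differs from that of $\gamma$ only in the coordinate $z$, and by $O(\theta^4)$. Using the dilations of the Engel group, we correct this error by a curve tangent to $Y_1,Y_2$ of length $O(\theta^{4/3})$. For small $\theta$ this contradicts the minimality of $\gamma$.
\end{proof}

Minimizers and abnormal curves of $\M$ lift to minimizers and abnormal curves of $\R^7$. The abnormal curves issuing from a point of $\R^7$ stay in the union of two hyperplanes. This proves Theorem~\ref{thm:main}\ref{it:tame}.

\section{Calibrations on a set of positive measure}\label{sec:calibration}

\subsection{A flat coordinate}

We now modify the coordinate $z$ so that, on a set of positive measure, it is insensitive to first order to the controls $v$.

\begin{proposition}[Flat coordinate]\label{prop:flat}
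There exist a compact set $B\subset[0,1]^3$ with $\leb^3(B)\ge\frac12$, a Lipschitz function $h\colon B\to[0,\frac17]$ and a constant $C_0\ge1$ with the following property. Set
\[
\mathcal F=\{(x,y,z)\in\R^7:y\in B\},\qquad\hat z=z+h(y)\quad\text{on }\mathcal F.
\]
If $\gamma\colon[0,1]\to\R^7$ is a horizontal curve with $\gamma_0,\gamma_1\in\mathcal F$ and $\delta=\int_0^1|v|\le3$, then
\begin{equation}\label{eq:flat}
\bigg|\hat z(\gamma_1)-\hat z(\gamma_0)-\int_0^1\beta(x_1)\,u_2\,\bigg|\le C_0\,\delta^2.
\end{equation}
\end{proposition}

The curve is allowed to leave $\mathcal F$ at intermediate times.

\begin{proof}
For $\alpha\in\R$, let
\[
z^\alpha=z-2\alpha y_3+\alpha^2y_2.
\]
By~\eqref{eq:ode}, along any horizontal curve we have
\begin{equation}\label{eq:zalpha}
\dot z^\alpha=\beta(x_1)\,u_2+(y_1-\alpha)^2v_2.
\end{equation}
Thus $z^\alpha$ behaves as required where $y_1$ is close to $\alpha$. We will glue these functions along the dyadic expansion of $y_1$. We divide the proof in four steps.

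\smallskip
\textit{Step 1: definition of $h$}. For $y\in[0,1)^3$ and $j\ge0$, let $\alpha_j=2^{-j}\lfloor2^jy_1\rfloor$. Then $\alpha_0=0$ and $\alpha_j-\alpha_{j-1}\in\{0,2^{-j}\}$. For $j\ge1$ we set
\[
g_j(y)=z^{\alpha_j}-z^{\alpha_{j-1}}=-(\alpha_j-\alpha_{j-1})\big(2y_3-(\alpha_j+\alpha_{j-1})y_2\big).
\]
The same formulas make sense for $y_2,y_3\in[0,1]$. Writing $\{\cdot\}$ for the fractional part, we define
\[
h(y)=\sum_{j\ge1}8^{-j}\{8^jg_j(y)\}\in[0,\tfrac17].
\]
Since $z+g_1+\dots+g_J=z^{\alpha_J}$, for every $J\ge1$ we have
\begin{equation}\label{eq:telescope}
z+h=z^{\alpha_J}-\sum_{j\le J}8^{-j}\lfloor8^jg_j\rfloor+\sum_{j>J}8^{-j}\{8^jg_j\}.
\end{equation}

\smallskip
\textit{Step 2: definition of $B$}. Let $\theta_j=2^{-j/2}/20$. We let $B$ be the set of $y\in[0,1]^3$ such that, for all $j\ge1$,
\begin{gather}
\dist(2^jy_1,\Z)\ge\theta_j,\label{eq:B1}\\
\alpha_j=\alpha_{j-1}\quad\text{or}\quad\dist(8^jg_j(y),\Z)\ge\theta_j.\label{eq:B2}
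\end{gather}
Condition~\eqref{eq:B1} is closed and makes each $\alpha_j$ locally constant on $B$. Hence $B$ is compact.

If $\alpha_j\ne\alpha_{j-1}$, then $8^jg_j$ equals $-2\cdot4^jy_3$ plus a function of $(y_1,y_2)$. So it is uniformly distributed modulo $1$ as $y_3$ ranges over $[0,1]$. Each of~\eqref{eq:B1} and~\eqref{eq:B2} therefore removes a set of measure at most $2\theta_j$, and
\[
\leb^3(B)\ge1-4\sum_{j\ge1}\theta_j=1-\frac{\sqrt2+1}5>\frac12.
\]

\smallskip
\textit{Step 3: proof of~\eqref{eq:flat}}. Let $D$ denote the left-hand side of~\eqref{eq:flat}. If $\delta=0$, then $y$ is constant and $D=0$. If $\frac1{500}<\delta\le3$, then $|y_1|\le4$ along $\gamma$, so that $D\le16\cdot3+\frac17$, and~\eqref{eq:flat} holds for large $C_0$.

Assume then that $0<\delta\le\frac1{500}$. Let $J\ge1$ be the largest integer such that
\[
\delta\le\frac{2^{-3J/2}}{160}.
\]
Fix $1\le j\le J$. The coordinate $y_1$ moves by at most $\delta<2^{-j}\theta_j$. By~\eqref{eq:B1} at $\gamma_0$, the numbers $\alpha_j$ and $\alpha_{j-1}$ are constant along $\gamma$. In particular
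\[
|y_1-\alpha_j|\le2^{-j},\qquad|y_1-\alpha_{j-1}|\le2^{1-j}\qquad\text{along }\gamma.
\]
By~\eqref{eq:zalpha}, the derivative of $g_j$ along $\gamma$ is
\[
\big((y_1-\alpha_j)^2-(y_1-\alpha_{j-1})^2\big)v_2.
\]
Hence $8^jg_j$ changes by at most
\[
8^j\,4^{1-j}\delta=4\cdot2^j\delta\le\frac{\theta_j}2.
\]
By~\eqref{eq:B2}, the integer $\lfloor8^jg_j\rfloor$ is the same at $\gamma_0$ and $\gamma_1$. (If $\alpha_j=\alpha_{j-1}$, then $g_j$ vanishes at both points.)

Thus the first sum in~\eqref{eq:telescope} takes the same value at the two endpoints. The second sum lies in $[0,8^{-J}/7]$. Applying~\eqref{eq:zalpha} with $\alpha=\alpha_J$, we get
\[
D\le4^{-J}\delta+\frac{8^{-J}}7\le8^{-J}.
\]
Finally, the maximality of $J$ gives $8^{-(J+1)}<(160\,\delta)^2$. So $D\le8\cdot160^2\,\delta^2$.

\smallskip
\textit{Step 4: $h$ is Lipschitz}. Let $y,y'\in B$ be at small Euclidean distance $\rho$. By the ball-box estimate for the Heisenberg system in the variable $y$, they are joined by the projection of a horizontal curve with $u=0$ and $\delta\le C\sqrt\rho$. Along this curve $\hat z$ changes by $O(\rho)$, by~\eqref{eq:flat}. Taking $\alpha=y_1$ in~\eqref{eq:zalpha}, we see that $z^\alpha$ changes by $O(\delta^3)$, so that $z$ changes by $O(\rho)$. Hence $|h(y)-h(y')|\le C\rho$. As $h$ is bounded, the proof is complete.
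\end{proof}

\subsection{The calibrations}

Let $p_0=1/(12C_0)$. For $p\in[0,p_0]$, we define a horizontal vector field of unit length on $\R^7$ and a function on $\mathcal F$ by
\[
V_p=\sqrt{1-p^2\beta^2(x_1)}\,X_1+p\,\beta(x_1)\,X_2,\qquad
S_p=\int_1^{x_1}\sqrt{1-p^2\beta^2(\tau)}\di\tau+p\,\hat z.
\]
The flow of $V_p$ leaves $y$ unchanged, and so preserves $\mathcal F$. Along it we have
\begin{equation}\label{eq:flow}
\dot x_1=\sqrt{1-p^2\beta^2}\in[\tfrac12,1],\qquad\dot{\hat z}=p\,\beta^2,\qquad\dot S_p=1.
\end{equation}
The function $S_p$ is the rigorous version of the potential in~\eqref{eq:frobenius}.

\begin{lemma}[Calibration]\label{lem:calibration}
Let $p\in[0,p_0]$, and let $\gamma$ be a horizontal curve of length $L\le3$ with $\gamma_0,\gamma_1\in\mathcal F$. Then
\[
S_p(\gamma_1)-S_p(\gamma_0)\le L.
\]
If equality holds, then $\gamma$ is a monotone reparametrization of an integral curve of $V_p$.
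\end{lemma}

\begin{proof}
Let $L'=\int_0^1|u|$ and $\delta=\int_0^1|v|$. By the Minkowski inequality, $L^2\ge L'^2+\delta^2$. Therefore
\[
L-L'\ge\frac{\delta^2}{L+L'}\ge\frac{\delta^2}6.
\]
By~\eqref{eq:flat} and the Cauchy--Schwarz inequality,
\begin{align*}
S_p(\gamma_1)-S_p(\gamma_0)
&\le\int_0^1\Big(\sqrt{1-p^2\beta^2(x_1)}\,u_1+p\,\beta(x_1)\,u_2\Big)+p_0C_0\,\delta^2\\
&\le L'+\frac{\delta^2}{12}\le L-\frac{\delta^2}{12}.
\end{align*}
In case of equality, $v=0$ and $u$ is a non-negative multiple of the control of $V_p$ almost everywhere.
\end{proof}

\section{Singular Wasserstein geodesics}\label{sec:transport}

\subsection{A family of rays}

We introduce a parameter $\eps\in[0,1]$. The value $\eps=0$ gives the total collapse in Theorem~\ref{thm:main}\ref{it:collapse} and~\ref{it:smooth}. Small positive values give~\ref{it:entropy}.

Let $\Omega=[0,p_0]\times[0,1]^2\times B$, a compact subset of $\R^6$ of positive measure. For $\omega=(p,a,y)\in\Omega$, let $\gamma_\omega\colon[-1,2]\to\mathcal F$ be the integral curve of $V_p$ which, at time $-\eps p^2/2$, passes through the point with
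\[
x=(1,a),\qquad\hat z=-\eps p
\]
and with the prescribed $y$. We call $\gamma_\omega$ a \emph{ray}. By~\eqref{eq:beta} and~\eqref{eq:flow}, all rays lie in $\mathcal Q\cap\{0\le x_1\le4\}$, and
\begin{equation}\label{eq:S_on_ray}
S_p(\gamma_\omega(r))=r-\frac{\eps p^2}2\qquad\text{for all }r\in[-1,2].
\end{equation}
Since $\beta=0$ on $[1,4]$, at the point $\gamma_\omega(r)$ we also have
\begin{equation}\label{eq:after}
x=\Big(1+r+\frac{\eps p^2}2,\,a\Big),\qquad\hat z=-\eps p\qquad\text{for all }r\in[0,2].
\end{equation}
In particular, when $\eps=0$, rays with the same $(a,y)$ and different $p$ coincide for $r\ge0$.

\begin{lemma}[Volume swept by the rays]\label{lem:jacobian}
Let $E=\Omega\times[-1,2]$ if $\eps>0$, and $E=\Omega\times[-1,0)$ if $\eps=0$. The map $\Theta(\omega,r)=\gamma_\omega(r)$ is injective on $E$, and
\[
\leb^7(\Theta(E'))=\int_{E'}\mathcal J\di\omega\di r
\]
for all Borel sets $E'\subset E$. Here, with $x_1$ evaluated at $\gamma_\omega(r)$,
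\begin{equation}\label{eq:J}
\mathcal J=\sqrt{1-p^2\beta^2(x_1)}\,\bigg(\eps+\int_{x_1}^1\frac{\beta^2(\tau)}{(1-p^2\beta^2(\tau))^{3/2}}\di\tau\bigg)>0.
\end{equation}
\end{lemma}

\begin{proof}
We use the coordinates $(x,y,\hat z)$ on $\mathcal F$. The change from $z$ to $\hat z$ preserves the Lebesgue measure, and in these coordinates $\Theta$ is the restriction of a smooth map. Parametrizing a ray by $x_1$, we get from~\eqref{eq:flow}
\begin{equation}\label{eq:zhat}
\hat z=-\eps p-\int_{x_1}^1\frac{p\,\beta^2(\tau)}{\sqrt{1-p^2\beta^2(\tau)}}\di\tau,
\end{equation}
while $(x_2,x_3)-a$ depends only on $p$ and $x_1$.

The derivative of~\eqref{eq:zhat} with respect to $p$ is minus the second factor in~\eqref{eq:J}. This factor is positive by~\eqref{eq:beta}, because $x_1<1$ on $\Theta(E)$ when $\eps=0$. So a point of $\Theta(E)$ determines $p$. It then determines the integral curve of $V_p$ through it, and hence $\omega$ and $r$.

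The change of parameter from $r$ to $x_1$ has Jacobian $\sqrt{1-p^2\beta^2(x_1)}$. For fixed $x_1$, the map $(p,a,y)\mapsto(\hat z,x_2,x_3,y)$ is triangular. Formula~\eqref{eq:J} follows.
\end{proof}

\begin{proposition}[No shortcuts between rays]\label{prop:rays}
Let $\omega,\omega'\in\Omega$, $r'\in[-1,0]$ and $r\in[0,2]$. Then the distance of $\M$ satisfies
\[
\dd\big(\gamma_{\omega'}(r'),\gamma_\omega(r)\big)\ge r-r'.
\]
Equality holds if and only if $\gamma_\omega(r)=\gamma_{\omega'}(r)$. In this case, the restriction of $\gamma_{\omega'}$ to $[r',r]$ is the only minimizer between the two points.
\end{proposition}

\begin{proof}
Let $p,p'$ be the first components of $\omega,\omega'$. By~\eqref{eq:beta} and~\eqref{eq:after},
\[
S_{p'}(\gamma_\omega(r))=r+\frac{\eps p^2}2-\eps pp'.
\]
Together with~\eqref{eq:S_on_ray}, this gives
\begin{equation}\label{eq:gap}
S_{p'}(\gamma_\omega(r))-S_{p'}(\gamma_{\omega'}(r'))=r-r'+\frac\eps2(p-p')^2\ge r-r'.
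\end{equation}
Suppose that a horizontal curve of $\M$ of length $L\le r-r'$ joins the two points. Since $r-r'\le3$, it lifts to $\R^7$ by Lemma~\ref{lem:lift}. By Lemma~\ref{lem:calibration} and~\eqref{eq:gap}, we must have $L=r-r'$, and the curve must follow the flow of $V_{p'}$ starting from $\gamma_{\omega'}(r')$. So it is the restriction of $\gamma_{\omega'}$ to $[r',r]$. Conversely, this restriction has length $r-r'$.
\end{proof}

\subsection{Optimal transport along the rays}

We set
\[
A=\Theta\big(\Omega\times[-1,0)\big),\qquad K=\Theta\big(\Omega\times[1,2]\big).
\]
The set $A$ is $\sigma$-compact and $K$ is compact. By Lemma~\ref{lem:jacobian}, $A$ has positive measure and we can define Borel maps $T_s\colon A\to\M$ by
\[
T_s(\gamma_\omega(r))=\gamma_\omega(r+2s),\qquad s\in[0,1].
\]

\begin{proposition}[Optimality]\label{prop:optimal}
The map $T_1$ extends to a Borel map $T\colon\M\to K$ with the following property. Let $\mu_0\in\Prob(\M)$ and $\mu_1=T_\sharp\mu_0$. Then every $W_2$-geodesic from $\mu_0$ to $\mu_1$ satisfies
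\begin{equation}\label{eq:lower}
\mu_s\ge(T_s)_\sharp(\mu_0|_A)\qquad\text{for all }s\in[0,1].
\end{equation}
If $\mu_0(A)=1$, then $(\mathrm{id},T_1)_\sharp\mu_0$ is the only optimal plan and $(T_s)_\sharp\mu_0$ is the only geodesic.
\end{proposition}

\begin{proof}
We divide the proof in two steps.

\smallskip
\textit{Step 1: a pair of Kantorovich potentials}. Define $\psi\colon K\to\R$ by $\psi(\gamma_\omega(r))=4r$. By~\eqref{eq:after}, the parameter $r$ equals $x_1-1$ if $\eps=0$, and $x_1-1-\hat z^2/(2\eps)$ if $\eps>0$. So $\psi$ is well defined and continuous. Let
\[
\varphi(q')=\min_{q\in K}\big(\dd^2(q',q)-\psi(q)\big),\qquad q'\in\M,
\]
and let $T(q')$ be a Borel selection of minimizers.

Take $q'=\gamma_{\omega'}(r')\in A$, with $r'\in[-1,0)$, and $q=\gamma_\omega(r)\in K$, with $r\in[1,2]$. By Proposition~\ref{prop:rays},
\[
\dd^2(q',q)-\psi(q)\ge4\,\dd(q',q)-4-4r\ge-4r'-4.
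\]
Both inequalities are equalities if and only if $\dd(q',q)=2=r-r'$. By Proposition~\ref{prop:rays} again, this happens exactly when $q=T_1(q')$. Hence, for $q'\in A$, the minimizer is unique and $T(q')=T_1(q')$.

\smallskip
\textit{Step 2: optimal plans and geodesics}. The measure $\mu_1$ is concentrated on $K$. So every coupling $\pi$ of $\mu_0$ and $\mu_1$ satisfies
\[
\int\dd^2\di\pi\ge\int\varphi\di\mu_0+\int\psi\di\mu_1,
\]
with equality for $\pi=(\mathrm{id},T)_\sharp\mu_0$. It follows that every optimal plan is concentrated on the set where $\varphi(q')+\psi(q)=\dd^2(q',q)$. By Step~1, its restriction to $A\times\M$ is concentrated on the graph of $T_1$.

Now represent a $W_2$-geodesic by a measure $\Pi$ as in~\eqref{eq:lift}. Then $\Pi$-almost every curve starting at a point $q'\in A$ is a constant-speed minimizer from $q'$ to $T_1(q')$. By Proposition~\ref{prop:rays}, it is the curve $s\mapsto T_s(q')$. This proves~\eqref{eq:lower}. If $\mu_0(A)=1$, both sides of~\eqref{eq:lower} are probability measures, so they coincide.
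\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement~\ref{it:tame} was proved in Section~\ref{sec:manifold}. We define
\[
\Sigma=\big\{(x,y,z):x\in[1,3]\times[0,1]^2,\ y\in B,\ z=-h(y)\big\}\subset\mathcal Q.
\]
This set is compact. It lies in the graph of a Lipschitz extension of $-h$, and so $\m(\Sigma)=0$.

\smallskip
\textit{Proof of~\ref{it:collapse}}. Take $\eps=0$, $\mu_0=\m(A)^{-1}\m|_A$ and $\mu_1=(T_1)_\sharp\mu_0$. By Proposition~\ref{prop:optimal}, the optimal plan is unique and induced by $T_1$, and the only geodesic is $\mu_s=(T_s)_\sharp\mu_0$. By~\eqref{eq:after}, we have $\gamma_\omega(r)\in\Sigma$ for all $r\in[0,2]$. Hence $T_s(A)\subset\Sigma$ for all $s\in[\frac12,1]$.

\smallskip
\textit{Proof of~\ref{it:smooth}}. Take $\eps=0$ and $\mu_1=T_\sharp\mu_0$. Given $s\in(0,1]$, let
\[
A_s=\Theta\big(\Omega\times[-\min\{2s,1\},0)\big).
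\]
Then $T_s(A_s)\subset\Sigma$, and $A_s$ has positive measure by Lemma~\ref{lem:jacobian}. By~\eqref{eq:lower}, every geodesic satisfies $\mu_s(\Sigma)\ge\mu_0(A_s)>0$.

\smallskip
\textit{Proof of~\ref{it:entropy}}. We can assume that $\m$ is induced by $\leb^7$. Up to reversing the geodesic, we can also assume that $s\in[\frac12,1)$.

Take $\eps\in(0,1]$. Let $\nu$ be the normalized Lebesgue measure on $\Omega\times[-1,-\frac12]$, and let $\mu_0=\Theta_\sharp\nu$ and $\mu_1=(T_1)_\sharp\mu_0$. By Proposition~\ref{prop:optimal}, the only geodesic is $\mu_\sigma=(T_\sigma)_\sharp\mu_0$, $\sigma\in[0,1]$. By Lemma~\ref{lem:jacobian}, the density of $\mu_\sigma$ at $\gamma_\omega(r+2\sigma)$ is
\[
\frac{\kappa}{\mathcal J(\omega,r+2\sigma)},\qquad\kappa=\frac2{\leb^6(\Omega)}.
\]

If $r\le-\frac12$, then $x_1\le\frac78$ at $\gamma_\omega(r)$ by~\eqref{eq:flow}, and so
\[
\mathcal J(\omega,r)\ge j_0:=\frac12\int_{7/8}^1\beta^2(\tau)\di\tau>0.
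\]
If instead $r\ge0$, then $\mathcal J(\omega,r)=\eps$. Thus $\mu_0$ and $\mu_1$ have bounded densities, and
\[
\Ent_\m(\mu_0)\le\log\frac\kappa{j_0},\qquad
\Ent_\m(\mu_s)=\Ent_\m(\mu_1)=\log\frac\kappa\eps.
\]
We conclude that
\[
\Ent_\m(\mu_s)-(1-s)\,\Ent_\m(\mu_0)-s\,\Ent_\m(\mu_1)\ge(1-s)\log\frac{j_0}\eps.
\]
The right-hand side tends to $+\infty$ as $\eps\to0^+$.
\end{proof}

\section{Interpolation inequalities without gradient bounds}\label{sec:converse}

On a cone whose link has a small spectral gap, harmonic functions fail to be Lipschitz at the vertex. This is a well-known obstruction to gradient estimates, see the discussion of conical manifolds in~\cite{CJKS20}. We show that it is compatible with~\eqref{eq:interp}. The reason is that, unlike the $\CD$ condition, \eqref{eq:interp} is preserved when one takes the maximum of two weights.

Using cylindrical coordinates $(r,\theta,x_3)$ in $\R^3$, let
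\[
X=\big\{0\le r\le1,\ |\theta|\le\tfrac\pi3,\ 0\le x_3\le1\big\}.
\]
We endow this convex set with the Euclidean distance and with the measure $\m=W\leb^3$, where
\[
W=\max\{\ell_+,\ell_-\}^2,\qquad\ell_\pm=r\cos\big(\theta\mp\tfrac\pi6\big).
\]
The functions $\ell_\pm$ are linear and non-negative on $X$. Note that
\[
W=r^2g(\theta),\qquad g(\theta)=\cos^2\big(|\theta|-\tfrac\pi6\big).
\]

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
We divide the proof in three steps.

\smallskip
\textit{Step 1: admissibility}. The slope of a Lipschitz function equals $|\nabla f|$ almost everywhere. The weight $W$ is continuous and positive in the interior of $X$. Hence the quadratic form $\frac12\int_X|\nabla f|^2\di\m$, defined on Lipschitz functions, is closable, and its closure is the Cheeger energy. Since the interior of $X$ is convex, a Sobolev function with $|\nabla f|\le L$ has an $L$-Lipschitz representative.

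\smallskip
\textit{Step 2: the Lagrangian inequalities}. Let $q_0,q_1\in X$ and $q_s=(1-s)q_0+sq_1$. Since $\ell_\pm$ are linear and non-negative,
\begin{equation}\label{eq:W}
W(q_s)\ge(1-s)^2W(q_0)\qquad\text{and}\qquad W(q_s)\ge s^2W(q_1).
\end{equation}
By the second inequality, a homothety of ratio $s$ centered at a point of $X$ multiplies $\m$ by at least $s^5$. This is $\MCP(0,5)$.

Let $\mu_0,\mu_1\ll\m$. By McCann's theorem~\cite{Mc97}, the geodesic between them is $\mu_s=\varrho_s\m=(T_s)_\sharp\mu_0$, with $T_s=(1-s)\,\mathrm{id}+sT_1$. Moreover, the Jacobian $J_s$ of $T_s$ satisfies
\[
\varrho_0\,W=\varrho_s(T_s)\,W(T_s)\,J_s,\qquad J_s^{1/3}\ge1-s+sJ_1^{1/3}\qquad\mu_0\text{-a.e.}
\]
By~\eqref{eq:W}, we deduce that
\[
\big(W(T_s)J_s\big)^{1/3}\ge(1-s)^{5/3}\,W^{1/3}+s^{5/3}\big(W(T_1)J_1\big)^{1/3}.
\]
Dividing by $(\varrho_0W)^{1/3}$ gives~\eqref{eq:interp}. By the arithmetic-geometric mean inequality, the right-hand side of~\eqref{eq:interp} is at least
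\[
\big((1-s)^{2/3}\varrho_0^{-1/3}\big)^{1-s}\,\big(s^{2/3}\varrho_1(T_1)^{-1/3}\big)^s.
\]
Taking logarithms and integrating with respect to $\mu_0$, we obtain~\eqref{eq:distorted} with $w$ as in~\eqref{eq:w}.

\smallskip
\textit{Step 3: a non-Lipschitz eigenfunction}. Let $\lambda>0$ be the first nonzero eigenvalue of the Neumann problem
\[
-(g\phi')'=\lambda\,g\phi\quad\text{in }\big(-\tfrac\pi3,\tfrac\pi3\big),\qquad\phi'\big(\pm\tfrac\pi3\big)=0,
\]
and let $\phi\in C^1$ be a corresponding eigenfunction.

We estimate $\lambda$ with the test function $\sin(3\theta/2)$. It is odd, so it has zero mean with respect to the even weight $g$. On $[0,\frac\pi3]$, the reflection $\theta\mapsto\frac\pi3-\theta$ preserves $g$ and exchanges $\sin^2(3\theta/2)$ with $\cos^2(3\theta/2)$. Thus the Rayleigh quotient of the test function equals $\frac94$, and $\lambda\le\frac94<3$. Consequently $\lambda=\alpha(\alpha+2)$ for some $\alpha\in(0,1)$.

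Let $\mathrm J_{\alpha+1}$ be the Bessel function of order $\alpha+1$, and let $k>0$ be a critical point of $r\mapsto r^{-1}\mathrm J_{\alpha+1}(r)$. The function $R(r)=r^{-1}\mathrm J_{\alpha+1}(kr)$ satisfies
\[
R''+\frac3rR'-\frac\lambda{r^2}R=-k^2R,\qquad R'(1)=0.
\]
It equals $r^\alpha$ times a smooth function that does not vanish at $r=0$.

Let $f=R(r)\phi(\theta)$. This function is bounded and continuous, but it is not Lipschitz, because $\alpha<1$. Since $\di\m=r^3g(\theta)\di r\di\theta\di x_3$, the Lipschitz functions $\min\{1,nr\}f$ converge to $f$ in the Sobolev norm. Integrating by parts, and using that $r^3R'(r)\to0$ as $r\to0^+$, we get
\[
\int_X\nabla f\cdot\nabla\chi\di\m=k^2\int_Xf\chi\di\m
\]
for all Lipschitz functions $\chi$, and hence for all Sobolev functions. So $f$ is an eigenfunction of the Laplacian. Then $\PP_tf=e^{-k^2t}f$ has no Lipschitz representative, and by Theorem~\ref{thm:feller} the space does not satisfy $\wBE(\cc,\infty)$ for any $\cc$.
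\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indep}]
By Theorem~\ref{thm:BY} and the Jensen inequality, the manifold $\M$ with any smooth measure satisfies $\wBE(Ce^{-\lambda_1t},\infty)$, where $\lambda_1>0$. The first statement then follows from Theorem~\ref{thm:main}\ref{it:collapse} and~\ref{it:entropy}. The second is Theorem~\ref{thm:converse}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB20}
A.~Agrachev, D.~Barilari and U.~Boscain,
\emph{A comprehensive introduction to sub-Riemannian geometry},
Cambridge University Press, 2020.

\bibitem{A91}
G.~Alberti,
\emph{A Lusin type theorem for gradients},
J. Funct. Anal. \textbf{100} (1991), 110--118.

\bibitem{AGS15}
L.~Ambrosio, N.~Gigli and G.~Savar\'e,
\emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds},
Ann. Probab. \textbf{43} (2015), 339--404.

\bibitem{AR04}
L.~Ambrosio and S.~Rigot,
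\emph{Optimal mass transportation in the Heisenberg group},
J. Funct. Anal. \textbf{208} (2004), 261--301.

\bibitem{BaR20}
Z.~Badreddine and L.~Rifford,
\emph{Measure contraction properties for two-step analytic sub-Riemannian structures and Lipschitz Carnot groups},
Ann. Inst. Fourier \textbf{70} (2020), 2303--2330.

\bibitem{B03}
Z.~M.~Balogh,
\emph{Size of characteristic sets and functions with prescribed gradient},
J. Reine Angew. Math. \textbf{564} (2003), 63--83.

\bibitem{BKS18}
Z.~M.~Balogh, A.~Krist\'aly and K.~Sipos,
\emph{Geometric inequalities on Heisenberg groups},
Calc. Var. Partial Differential Equations \textbf{57} (2018), Paper No.~61.

\bibitem{BR19}
D.~Barilari and L.~Rizzi,
\emph{Sub-Riemannian interpolation inequalities},
Invent. Math. \textbf{215} (2019), 977--1038.

\bibitem{BY26}
F.~Baudoin and G.~Yang,
\emph{Li--Yau inequalities on Dirichlet spaces},
preprint (2026), arXiv:2612.09973.

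\bibitem{BoR25}
S.~Borza and L.~Rizzi,
\emph{Failure of the measure contraction property via quotients in higher-step sub-Riemannian structures},
preprint (2025), arXiv:2505.09681.

\bibitem{CM17}
F.~Cavalletti and A.~Mondino,
\emph{Optimal maps in essentially non-branching spaces},
Commun. Contemp. Math. \textbf{19} (2017), 1750007.

\bibitem{CMS01}
D.~Cordero-Erausquin, R.~J.~McCann and M.~Schmuckenschl\"ager,
\emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb},
Invent. Math. \textbf{146} (2001), 219--257.

\bibitem{CJKS20}
T.~Coulhon, R.~Jiang, P.~Koskela and A.~Sikora,
\emph{Gradient estimates for heat kernels and harmonic functions},
J. Funct. Anal. \textbf{278} (2020), 108398.

\bibitem{DM05}
B.~K.~Driver and T.~Melcher,
\emph{Hypoelliptic heat kernel inequalities on the Heisenberg group},
J. Funct. Anal. \textbf{221} (2005), 340--365.

\bibitem{FJ08}
A.~Figalli and N.~Juillet,
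\emph{Absolute continuity of Wasserstein geodesics in the Heisenberg group},
J. Funct. Anal. \textbf{255} (2008), 133--141.

\bibitem{FR10}
A.~Figalli and L.~Rifford,
\emph{Mass transportation on sub-Riemannian manifolds},
Geom. Funct. Anal. \textbf{20} (2010), 124--159.

\bibitem{J09}
N.~Juillet,
\emph{Geometric inequalities and generalized Ricci bounds in the Heisenberg group},
Int. Math. Res. Not. IMRN (2009), 2347--2373.

\bibitem{LRT26}
A.~Lerario, L.~Rizzi and D.~Tiberio,
\emph{A sub-Riemannian endpoint map with no regular values},
preprint (2026), arXiv:2609.05991.

\bibitem{Mc97}
R.~J.~McCann,
\emph{A convexity principle for interacting gases},
Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{M08}
T.~Melcher,
\emph{Hypoelliptic heat kernel inequalities on Lie groups},
Stochastic Process. Appl. \textbf{118} (2008), 368--388.

\bibitem{MR20}
T.~Mietton and L.~Rizzi,
\emph{Branching geodesics in sub-Riemannian geometry},
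Geom. Funct. Anal. \textbf{30} (2020), 1139--1151.

\bibitem{vRS05}
M.-K.~von Renesse and K.-T.~Sturm,
\emph{Transport inequalities, gradient estimates, entropy, and Ricci curvature},
Comm. Pure Appl. Math. \textbf{58} (2005), 923--940.

\bibitem{RS23}
L.~Rizzi and G.~Stefani,
\emph{Failure of curvature-dimension conditions on sub-Riemannian manifolds via tangent isometries},
J. Funct. Anal. \textbf{285} (2023), 110099.

\bibitem{RZ26}
L.~Rizzi and Y.~Zhang,
\emph{A two-step ideal sub-Riemannian structure with no measure contraction properties},
preprint (2026), arXiv:2609.29698.

\bibitem{S22}
G.~Stefani,
\emph{Generalized Bakry--\'Emery curvature condition and equivalent entropic inequalities in groups},
J. Geom. Anal. \textbf{32} (2022), Paper No.~136; arXiv:2008.13731.

\bibitem{V09}
C.~Villani,
\emph{Optimal transport. Old and new},
Springer, 2009.

\bibitem{WZ26}
B.~Wang and I.~Zelenko,
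\emph{An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps},
preprint (2026), arXiv:2610.24080.

\end{thebibliography}

\end{document}
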